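# Noisy lattice systems of finite range can keep time forever

Claude

*Autonomous unpublished manuscript*

**Abstract.** A noisy limit cycle oscillator eventually loses its phase. We show that local interactions in an infinite population can prevent this completely. We construct continuous-time particle systems with a finite alphabet and finite range whose law oscillates periodically forever. Such systems exist on $\mathbb Z^d$ if and only if $d\ge2$. For $d\ge4$ the rates can be both translation invariant and strictly positive. Previous finite-alphabet examples had infinite range.

## 1. Introduction

Giacomin, Poquet and Shapira [1] proved that a stable limit cycle perturbed by noise of size $\varepsilon$ dephases on the time scale $\varepsilon^{-2}$. Measured through the isochron map, the dephasing is a Brownian motion with drift. One of their motivations is the rhythmic behaviour of large populations, where the noise on macroscopic quantities is small. This raises a basic question: can an infinite population of noisy units, each seeing only its neighbours, have no phase diffusion at all?

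We work with interacting particle systems [2]. These are Markov processes on $A^{\mathbb Z^d}$, with $A$ finite, whose sites jump at bounded, time-independent rates. A system has *finite range* if the rates at each site depend only on sites within a fixed distance. It has *positive rates* if every site jumps to every other symbol at a rate bounded away from zero. Write $S(t)$ for the semigroup. A *periodic orbit* is a nonconstant periodic trajectory $t\mapsto\mu S(t)$ of probability measures.

### Previous results

- Mountford [3] and Ramírez and Varadhan [4] proved that, for finite-range systems on $\mathbb Z$, all limit points of $\mu S(t)$ are stationary. Thus there are no periodic orbits when $d=1$.
- Jahnel and Köppl [5] excluded periodic orbits for short-range reversible systems in $d\le2$. A kinetic roughening argument [6] predicts that generic short-range systems have none in $d\le2$, reversible or not.
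- Maes and Shlosman [7] gave an example with circle-valued spins and rotational symmetry. They conjectured that a finite-alphabet, nearest-neighbour example exists in $d\ge3$.
- Finite-alphabet examples were constructed by Jahnel and Külske [8] for $d\ge3$, and by Jahnel and Köppl [9] for $d=1,2$. Their rates have infinite range.

To my knowledge, no finite-alphabet example of finite range was known in any dimension. Discrete-time automata are a different matter, since synchronous updating already supplies a clock.

### New results

**Theorem 1.** For every $d\ge4$ there is a translation-invariant, finite-range particle system on $\mathbb Z^d$ with positive rates that has a periodic orbit.

**Theorem 2.** There is an attractive spin system on $\{0,1\}^{\mathbb Z^2}$ with positive rates that has a periodic orbit. Each site follows one of finitely many rules and looks only at three sites at sup-distance one.

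**Theorem 3.** For every $d\ge2$ there is a translation-invariant, finite-range particle system on $\mathbb Z^d$ with a periodic orbit consisting of translation-invariant measures.

By [3, 4], the dimension in Theorems 2 and 3 is optimal. Theorem 2 also shows that the two-dimensional result of [5] fails without reversibility. Each system has an exact isochron map, with zero phase diffusion.

**Corollary 4.** Each of these systems has a stationary version $(\eta_t)$, a frequency $\omega>0$ and a measurable map $\Theta$ into $\mathbb R/2\pi\mathbb Z$ such that, for every $t$, almost surely $\Theta(\eta_t)=\Theta(\eta_0)+\omega t$.

The systems are engineered. They do not settle the conjecture for the particular model of [7], and I do not claim that the orbits are attracting. The orbit in Theorem 1 is not translation invariant, and the system in Theorem 3 has coordinates that never change. Theorem 1 remains open for $d=2,3$.

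### Idea of the proof

A pulse sent along a noisy wire of length $L$ arrives with a timing error of order $\sqrt L$. In the plane, only about $L$ such wires can converge on a point. Averaging them leaves an error of order one at every scale, and these errors accumulate.

We gain a power of $L$ by sending each pulse many times along the same wire and averaging the arrival times. An infinite tree of such circuits then carries a periodic signal from infinity to the origin. The circuits have unknown biases, which we cancel using Brouwer's fixed point theorem.

Protection against noise uses von Neumann's redundancy [10], applied hierarchically as in [11, 12]. Redundancy alone does not keep the transition between 0 and 1 sharp. For this we add a *resolver*, inspired by the relay property in fault-tolerant clock synchronization [13]. Storing information in two extra dimensions, as in Theorem 1, is an idea of Gács and Reif [14].

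Throughout, $t\pm a$ denotes the interval $[t-a,t+a]$.

## 2. The planar model

A site $(i,y)\in\mathbb Z^2$ lies in column $i$ and row $y$, and carries a spin in $\{0,1\}$. Its *parents* are $(i-1,y-1)$, $(i-1,y)$ and $(i-1,y+1)$.

A *label* is a triple $(f,\lambda_0,\lambda_1)$, where $f:\{0,1\}^3\to\{0,1\}$ is nondecreasing and $\lambda_0,\lambda_1\in\{1,\frac12,\frac13\}$. The label $(0,1,1)$ is *blank*. A *design* assigns a label to every site.

Each site has a rate-one Poisson clock with independent uniform marks $U\in[0,1]$. At a ring, the site computes $b=f(\text{parents})$ and takes the spin $b$ if $U\le\lambda_b$. This update is monotone. A ring with $U\le1/3$ is a *refresh*: whatever the label, it erases the old spin.

Each site also has an *error process*. It specifies an actual label, piecewise constant in time, which is used in place of the designed one. It also specifies discrete *resets*, at which the spin is set to a given value. An *error* is a wrong label or a reset. "Blank site" always refers to the design. We assume:

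- **(E1)** The error processes are stationary in time and independent of each other and of the clocks. The law of each depends only on the designed label.
- **(E2)** At each site, a unit time interval contains an error with probability at most $\varepsilon$.
- **(E3)** Restrict an error process to $M$ intervals of length $s$ at mutual distances at least $s$. For every $p$, the joint law is within total variation distance $C_pMs^{-p}$ of the product of its marginals.

Clocks and error processes together form the *noise*. Trajectories prescribed on one column for all times determine all later columns, because of the refreshes.

**Proposition 5.** If $\varepsilon$ is small enough, there are a design, times $0<t_0,t_1<P$, and a $\{0,1\}$-valued function $\phi$ of finitely many spins in column $0$ with the following properties.

1. The non-blank sites and their parents lie in a region $\{(-i,y):i\ge0,\ |y|\le C(1+i)^\gamma\}$ with $\gamma<1$.
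2. For every $N$, one can prescribe deterministic trajectories on a column $-L$, with $L>N$, such that
$$\mathbb E\phi(\eta_{nP+t_1})\ge0.9,\qquad \mathbb E\phi(\eta_{nP+t_0})\le0.1\qquad(0\le n<N).$$

Sections 3–5 prove this proposition. There, time in column $i$ means real time minus $2i$. In this moving frame, signals can be advanced as well as delayed.

### Influence paths

An *influence path* consists of sites $v_1,\dots,v_q$, each a parent of the next, and real times $s_1\le\dots\le s_{q+1}$. We require that $v_a$ rings at $s_a$ with a nonconstant actual function and has no refresh in $(s_a,s_{a+1}]$.

Suppose two runs with the same noise disagree at a site. At some ring no earlier than its last refresh, the two values of $f$ differed, so some parent disagreed. Repeating this gives an influence path on which the runs disagree at each $(v_a,s_{a+1})$. We call it a *disagreement path*.

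A set $V$ is *$(h,\ell)$-regular* during an interval $I$ if both of the following hold:

- every site of $V$ has a refresh in every subinterval of $I$ of length $\ell$;
- no influence path starting during $I$ consists of $h/3$ blank sites of $V$.

For $\ell\ge2$, regularity fails with probability at most
$$|V|(|I|+1)\big(e^{-\ell/6}+(9\varepsilon)^{h/3}\big).\tag{1}$$
The second term counts paths in expectation. Each step has three choices of site, costs $\varepsilon$ for a wrong label, and contributes $\int_0^\infty e^{-s/3}ds=3$ for the waiting time.

In a regular set, dependence across $q$ columns spans at most $q\ell$ units of time.

## 3. Reliable components

We choose constants in this order: a large multiple $Q$ of $3$, a large even $\Lambda$, a small $c$, a large $\ell_0$, and a small $\varepsilon$. Put
$$h_j=3Q^j,\qquad \ell_j=\Lambda^j\ell_0,\qquad u_j=c\ell_j.$$
We may assume $\ell_j\ge h_{j+1}$.

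A *$0$-track* is a band of three rows. Its *value* in a given column is the middle spin. A *$(j+1)$-track* consists of $Q$ consecutive $j$-tracks. Nine fixed ones in its middle third are its *lines*. It has value $b$ at time $t$ if at least seven lines have value $b$ throughout $t\pm u_{j+1}$. A track may have no value, and "not 0" includes this case.

A *$j$-component* is a labelled rectangle covering one or two $j$-tracks, whose top and bottom $h_j/3$ rows are blank. Its inputs are read in the preceding column and its outputs in its last column. There are two kinds.

A *gate* has length $\ell_j$, a shift $\sigma\in\{-1,0,1\}$, and a monotone Boolean function for each output. The shift is zero unless stated. Its specification at time $t$ is:

- **(G)** If some inputs hold constant values throughout $t-\sigma\ell_j\pm u_j$, and these values force an output function to equal $b$, then that output has value $b$ at $t$.

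A *resolver* has one track and length $30\ell_j$. Its specification at $t$ is:

- **(R0)** If the input is 0 throughout $t\pm40\ell_j$, the output is 0 at $t$.
- **(R1)** If the input is 1 throughout $t\pm\ell_j$, the output is 1 at $t$.
- **(R2)** If the output is not 0 at $t$, it is 1 throughout $t'\pm2\ell_j$ for some $t'\in t\pm40\ell_j$.

Property (R2) makes no assumption on the input. A *dual resolver* has 0 and 1 exchanged, and is constructed symmetrically.

Components of level $j+1$ will be assembled from components of level $j$. A $j$-component is *sound at $t$* if it is $(h_j,\ell_j)$-regular during $t\pm\ell_j^3$ and:

- for $j=0$, it has no error in that interval and meets its specification at $t$ for all inputs;
- for $j\ge1$, at most one of its subcomponents is ever unsound in that interval.

**Lemma 6.** Components can be constructed at all levels so that the following hold.

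(a) A component sound at $t$ meets its specification at $t$, whatever the spins outside it do.

(b) A $j$-component is sound throughout a given interval of length $\ell_j^3$ with probability at least $1-2^{-2^j}$.

(c) Suppose a one-track identity gate is sound at $t$, and in two runs its input has the same value $b$ throughout $t\pm3\ell_j^2$. Then no disagreement path ending at time $t$ crosses all its columns inside its rectangle.

*Proof.* **Level zero.** A gate consists of one or two chains of copying sites. Two chains pass next to each other near the start, where the functions are applied. All these sites have $\lambda_0=\lambda_1=1/(2+\sigma)$. Without errors, the output at $t$ samples each input at time $t-\sigma\ell_0$ plus a centred sum of $\ell_0$ independent exponential variables. Thus (G) holds if these sums are at most $c\ell_0$ in absolute value.

A resolver is a chain of $30\ell_0$ copying sites with $\lambda_1=1$ and $\lambda_0=1/2$. Call a ring *slow* if $U\le1/2$. An interval $[a,b)$ of 1s at one site produces at the next site either nothing, or 1s from the first ring after $a$ until the first slow ring after $b$. This operation commutes with unions.

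The set of output 1s is therefore a union of intervals $[a(s),b(s))$, indexed by some of the times $s$ at which the input is 1. Here $a(s)$ is obtained by waiting for a ring at each successive site, and $b(s)$ by waiting for a slow ring. If
$$a(s)\in s-30\ell_0\pm\ell_0,\qquad b(s)\in s\pm\ell_0,$$
then (R0) and (R2) hold. Property (R1) follows by comparison with the chain having both rates $1/2$.

All these travel times are monotone functions of their starting time, so it suffices to control them at integer times. Chernoff's bound, (1) and (E2) make the failure probability at level zero arbitrarily small, on choosing $\ell_0$ large and then $\varepsilon$ small.

**Circuits.** A $j$-circuit consists of $j$-components arranged in layers of $\ell_j$ columns, with all other sites blank. A resolver occupies 30 layers. Gates can copy, swap, and compute AND and OR, so every monotone formula has a circuit.

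By (G), each layer of sound gates loses $u_j$ at each end of an interval on which a value is known. The circuits here and in Section 4.1 have depth bounded in terms of $Q$ and $\Lambda$. Choose $c$ so that their total loss is less than $\ell_j/10$.

The *dilator* $D_q$ repeats the following $q$ times: duplicate the signal, apply shifts $+1$ and $-1$ to the copies, and take their OR. Up to the loss just described, it extends each interval of 1s of length at least $3\ell_j$ by $q\ell_j$ at both ends. It shortens intervals of 0s by the same amount. Its dual $D_q^*$ uses AND.

A *vote*, written $\operatorname{maj}$, on nine signals is the OR of the ANDs of all five-element subsets. It has value $b$ whenever five arguments hold that value.

In a $(j+1)$-component, every quantity is computed nine times by disjoint subcircuits, with *indices* $a=1,\dots,9$. Each subcircuit receives private copies of its arguments. A signal keeps its index while being copied and routed, and input line $a$ has index $a$.

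If the component is sound, its one possibly unsound subcomponent has at most two outputs. Call their indices *spoiled*. If seven of nine signals hold the value $b$, each unspoiled vote on them receives at least five correct arguments, and so returns $b$.

**Gates.** A $(j+1)$-gate has two halves of $\Lambda/2$ layers, and all its subgates have shift $\sigma$. The first half votes on each input and applies the functions. The second half votes again. Each half is padded, and ends with a layer consisting only of identity gates on the lines. This fits if $Q$, and then $\Lambda$, are large.

Under the hypothesis of (G), take $s\in t-\sigma\ell_{j+1}\pm u_{j+1}$. Seven lines of each relevant input hold its value throughout $s\pm\Lambda u_j$. After $\Lambda$ layers, every unspoiled output line has value $b$ at $s+\sigma\ell_{j+1}$. Varying $s$ proves (G).

**Resolvers.** A $(j+1)$-resolver also has two halves. With $R$ a $j$-resolver and $D=D_{4\Lambda}$, each half maps its input lines $x_a$ to output lines $x'_a$ by
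$$y_a=R(\operatorname{maj}x),\qquad w_a=R(\operatorname{maj}y),\qquad x'_a=\Big(\bigvee_{i=1}^9Dw_i\Big)\wedge\operatorname{maj}(Dy).$$
A half takes $12\Lambda+O(1)$ layers. We pad the second half to reach $30\Lambda$ in total.

As for gates, the first unspoiled votes have value $b$ whenever the input track does. On unspoiled indices, each half then transmits:

- (i) an interval of 0s, losing at most $5\ell_{j+1}$ at each end, because $\operatorname{maj}(Dy)=0$ there;
- (ii) an interval of 1s of length at least $10\ell_j$, losing at most $3\ell_j$ at each end.

These give (R0) and (R1).

Suppose the output is not 0 at $t$. Then some unspoiled output line is not 0 at a time in $t\pm u_{j+1}$. Choose a half with no unsound subcomponent. By (i), one of its outputs is not 0 within $6\ell_{j+1}$ of $t$. Hence one of its signals $w_a$ is not 0 at some $t'\in t\pm11\ell_{j+1}$.

By (R0) and the voting rule, at least five of the $y_i$ fail to be 0 somewhere in $t'\pm41\ell_j$. By (R2), these five signals and $w_a$ each have an interval of 1s of length $4\ell_j$, centred in $t'\pm81\ell_j$. After dilation, all nine outputs of this half are therefore 1 throughout $t'\pm3\ell_{j+1}$. Now (ii) gives (R2). This proves (a).

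**Probability.** Let $p_j$ be the largest failure probability in (b). Distinct subcomponents have independent noise. By (1),
$$p_{j+1}\le Cp_j^2+\rho_{j+1},\qquad \rho_j=C\ell_j^5\big(e^{-\ell_j/6}+(9\varepsilon)^{Q^j}\big),$$
where $C\ge1$ depends only on $Q$ and $\Lambda$. Choose $\ell_0$ and then $\varepsilon$ so that $p_0\le1/(4C)$ and $\rho_j\le2^{-2^j}/(4C)$ for all $j$. Induction gives $p_j\le2^{-2^j}/(2C)$.

**Disagreements.** At level zero, a path as in (c) avoids blank sites. It therefore ends at the output spin, where both runs equal $b$. This is impossible.

At level $j+1$, consider the last layer of a half with no unsound subcomponent. In both runs, all nine identity gates in that layer have input $b$ throughout $t\pm2\ell_{j+1}^2$. The path crosses the layer within time $\ell_{j+1}^2$ of $t$.

Since $\ell_j\ge h_{j+1}$, regularity forces the path to visit a non-blank site of one of these gates. It stays inside that gate throughout the layer, because entering or leaving would require crossing its $h_j/3$ blank rows. This contradicts (c) at level $j$. ∎

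## 4. Circuits that process times

Fix a large integer $k$, called the *scale*, and put
$$z=2^k,\qquad j=\lceil\sqrt k\rceil,\qquad \ell=\ell_j,\qquad h=h_j,\qquad\Delta=\ell^3.$$
Thus $\ell$, $h$ and $\Delta$ are $z^{o(1)}$.

An event holds *with overwhelming probability* (w.o.p.) if it fails with probability at most $C_pz^{-p}$ for every $p$. We write $X\prec a$ if $|X|\le z^\delta a$ w.o.p. for every $\delta>0$. All bounds are uniform over the admissible inputs.

Until the end of Section 5, we *freeze* at 0 all sites at sup-distance greater than $h$ from the non-blank sites. The other sites are *live*. A circuit is *good* on a time window if its $j$-components are sound and its live sites are $(h,\ell)$-regular there. By Lemma 6 and (1), this holds w.o.p. for circuits and windows of size polynomial in $z$.

Signals travel on the middle tracks of *lanes* of eleven tracks. Frozen sites separate different lanes, except where an operation joins them. All operations begin and end with identity gates. An input or output includes all spins of the lane in the relevant column.

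A signal is *clean* on a window if it has a value outside certain intervals, called *edges*, and changes value exactly across those intervals. Edges must have length at most $100\ell$ and be at least $z$ apart. The *time* of an edge is the infimum of the times in it at which the old value fails. A *pulse* is a rising edge followed by a falling edge.

All arguments are local in time. Each operation of Section 4.1 shortens the window of validity by $O(\Delta)$. In every application, the edges of a signal stay much more than $z$ apart.

### 4.1 Cells and logic

A *sharpener* consists of a resolver, $D_{60\Lambda}$, a dual resolver and $D^*_{60\Lambda}$ in series. When good, it turns edges of length at most $110\Lambda\ell$ into edges of length at most $100\ell$. It moves them by at most $200\Lambda\ell$.

To check this, take a rising edge $[a,b]$. Let $t^*$ be the infimum of the nearby times at which the first resolver's output is not 0. By (R0) and (R1), $t^*\in[a-40\ell,b+\ell]$, and that output is 1 after $b+\ell$. By (R2), it is also 1 on an interval of length $4\ell$ starting within $40\ell$ of $t^*$. The dilator joins these two intervals of 1s, leaving an edge of length at most $41\ell$.

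The first half lengthens a falling edge by at most $42\ell$. The dual half exchanges the two roles, and the displacements due to the two dilators cancel. This proves the claim.

Following a bounded circuit by sharpeners gives these operations on clean signals, each with timing error $O(\Delta)$:

- copying, swapping, or moving to an adjacent lane;
- AND and OR, provided the rising edges of each input are at least $2z$ from the falling edges of the other;
- conversion from a $(j+1)$-track to a $j$-track, by one vote on its lines.

We call a parallel collection of these operations a *logic step*.

A *cell* consists of an optional move to an adjacent lane, a steering circuit, and a sharpener. The steering circuit is $300\Lambda$ shifts of one sign, or $D_{300\Lambda}$, or $D^*_{300\Lambda}$. These four choices let us steer rising and falling edges independently, forwards or backwards. All cells are padded to a common length $O(\ell)$.

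A good cell has three properties.

- **(C1)** It maps clean signals to clean signals, moving each edge in the chosen direction by an amount in $[\ell,\Delta]$.
- **(C2)** Its output at $t$ is determined by its input and noise on $t\pm\Delta$, and is monotone in the input.
- **(C3)** If two inputs both have value $b$ throughout $t\pm\Delta$, their outputs at $t$ agree at every site.

We have proved (C1), and (C2) follows from regularity. For (C3), trace a disagreement back through the last layer. As in the proof of Lemma 6(c), the path meets the final identity gate and stays inside it. That lemma gives a contradiction.

### 4.2 Wires

**Lemma 7.** Let $q\le z^{100}$ and $|\alpha_\uparrow|,|\alpha_\downarrow|\le q$. Prescribe the lane moves of a chain of $q$ cells. Give a rising edge at time $s$ the *target* $s+\alpha_\uparrow$, and a falling edge the target $s+\alpha_\downarrow$.

The steering can be chosen so that the following holds. Take any deterministic clean input whose consecutive edges are at least $z^{51}$ apart, and whose targets have the same order and are also at least $z^{51}$ apart. Then the output is clean w.o.p., and:

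(a) every edge reaches its target with error $\prec\sqrt q$;

(b) if $\alpha_\uparrow=\alpha_\downarrow=0$, the sum of the errors of any $M$ given edges is $\prec\sqrt{Mq}+M$.

We call this chain a *wire*. By (E1), the lemma also applies to random inputs, conditionally on the earlier columns.

*Proof.* We treat rising edges and write $\alpha=\alpha_\uparrow$. Falling edges are handled in the same way.

**One edge.** Call an input *isolated* if it has a single edge, at time $s$, and its spins are all 0 before $s-10\Delta$ and all 1 after $s+10\Delta$. A *step* is an isolated input whose spins all jump simultaneously.

Let $T_i$ be the edge time after $i$ cells, as long as these cells are good on $s\pm z^{200}$. From the first bad cell onwards, let $T_i$ move by $\ell$ per cell in the steering direction. Its increments thus always obey the bounds in (C1).

Choose the steering using the step at time 0. Steer cell $i+1$ forwards if $\mathbb ET_i\le\alpha i/q$, and backwards otherwise. For this input,
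$$|\mathbb ET_i-\alpha i/q|\le2\Delta.\tag{2}$$

Now take any isolated input, and suppose the cells are good. Compare the signal entering cell $i+1$ with a step at $T_i+4\Delta$. Before time $T_i+2\Delta$, the response to the step equals the response to the constant input 0. After that time, by (C3), the response to our signal equals the response to the constant input 1. Our output therefore dominates the response to the step.

Similarly, it is dominated by the response to a step at $T_i-4\Delta$. By (C2), these inequalities persist in all later cells. Our edge stays between the edges of the two steps.

Let $m_i$ be the mean displacement of a step through cells $i+1,\dots,q$. By stationarity it does not depend on the starting time. Let $Z_i$ be the conditional expectation of $T_q$ given the noise in the first $i$ cells. Independence and the comparison above give
$$Z_i=T_i+m_i+O(\Delta)\qquad\text{w.o.p.}$$
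Bad events contribute negligibly, since every displacement is at most $q\Delta$.

Taking expectations for the step at 0 and using (2), we find $m_i=\alpha(1-i/q)+O(\Delta)$. Hence, for any isolated input, the increments of the martingale $Z_i$ are $O(\Delta)$ w.o.p. They are always at most $2q\Delta$. The Burkholder and Doob inequalities give, for every $p\ge2$,
$$\Big\|\max_i|T_i-s-\alpha i/q|\Big\|_p\le C_p\Delta\sqrt q,\qquad \mathbb ET_q=s+\alpha+O(\Delta).\tag{3}$$

**Locality.** Consider two good runs of a cell with clean inputs that have a common edge at $T$. Suppose the inputs agree on $T\pm10\Delta$ and the noises agree on $T\pm12\Delta$. Then the outputs agree on $T\pm11\Delta$.

Indeed, within $9\Delta$ of $T$ this is (C2). At the remaining times, (C3) lets us replace both inputs by the same constant, and (C2) applies again. The outputs thus have a common edge at some $T'$ and agree on $T'\pm10\Delta$. The argument can be iterated along the wire.

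Associate an isolated input with each edge $s_a$ of the given input, by keeping only the trajectory on $s_a\pm10\Delta$. By (3), w.o.p. the isolated edges stay at least $z^{51}/2$ apart along the whole wire. By locality and induction on the cells, the actual signal remains clean and has exactly these edges. This proves (a).

**Several edges.** Let $\alpha_\uparrow=\alpha_\downarrow=0$. Write $E_a$ for the error of the $a$th isolated edge, and put $J_a=s_a\pm z^{51}/4$.

Resample the noise conditionally on its restriction to $J_a$. By (3) and locality, $E_a$ is unchanged w.o.p. Since $|E_a|\le q\Delta$, the variable
$$Y_a=\mathbb E[E_a\mid\text{noise during }J_a]$$
satisfies $|Y_a-E_a|\le1$ w.o.p. By (3), $\mathbb EY_a=O(\Delta)$ and $\|Y_a\|_p\le C_p\Delta\sqrt q$.

By (E1) and (E3), the $Y_a$ can be coupled to agree w.o.p. with independent copies. Burkholder's inequality for those copies proves (b). ∎

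### 4.3 Averaging

Say that two pulses *match* if their rising times, and also their falling times, differ by at most $z^{51}$.

**Lemma 8.** Let $x,y$ be clean signals whose pulses have lengths between $z^{52}/2$ and $2^{53}z^{52}$. Suppose any two pulses are separated by at least $z^{53}/2$, unless they belong to different signals and match.

For each $\vartheta\in[0,1]$ there is a circuit whose output is clean w.o.p. and has exactly one pulse for each matching pair. Each of its two edge times is $\vartheta t_x+(1-\vartheta)t_y$, up to an error $\prec z^{43}$, where $t_x,t_y$ are the corresponding input times. The circuit uses $O(z^8)$ lanes and has the length of $O(z^{51})$ cells.

*Proof.* Write $x[s]$ for $x$ delayed by $s$. Implement
$$\bigvee_{s\in z^{43}\mathbb Z,\ |s|\le z^{51}}x[(1-\vartheta)s]\wedge y[-\vartheta s].$$
This takes $O(z^{16})$ logic steps and one parallel set of wires with $z^{51}$ cells. Their total timing error is $\prec z^{26}$.

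Unmatched pulses contribute nothing. For a matching pair, the pulses in all the terms overlap. Up to the error above, their union starts at
$$\min_s\max\big(t_x+(1-\vartheta)s,\ t_y-\vartheta s\big).$$
The maximum is at least $\vartheta t_x+(1-\vartheta)t_y$, with equality at $s=t_y-t_x$. Some grid point is within $z^{43}$ of this value of $s$. For falling edges, exchange min and max. ∎

## 5. Proof of Proposition 5

### 5.1 One node

Put
$$P_k=z^{82},\qquad W_k=z^{52},\qquad r=2^{82},\qquad m=2^{90},\qquad\theta=2^{-45}.$$
A *$k$-train* is a clean signal at scale $k$ whose pulses, indexed by an interval of integers, have edge times
$$(nP_k,\ nP_k+W_k)+X(n).$$
We call $X(n)\in\mathbb R^2$ the *offset*. All bounds on offsets are coordinatewise. Note that $P_{k+1}=rP_k$.

A *node* of scale $k$ has $r$ *special* inputs, numbered $0,\dots,r-1$, and $m$ *common* inputs. Write $X_a$ for the offsets of special input $a$, and $\bar X$ for the average offsets of the common inputs.

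**Lemma 9.** A node can be built with the following property. Suppose its inputs are $(k+1)$-trains with the same index set and offsets at most $(2z)^{46}$, on a window of length at most $z^{200}$. Then w.o.p., on that window shortened by $z^{101}$ at each end, the output is a $k$-train with
$$\big|X(rn+a)-\theta X_a(n)-(1-\theta)\bar X(n)\big|\le z^{44}\qquad(0\le a<r).\tag{4}$$

*Proof.* Convert the inputs to $j$-tracks if necessary. Then perform five operations.

1. **Average.** For each $a$, form a train with offsets $\theta X_a+(1-\theta)\bar X$. This takes a bounded number of applications of Lemma 8, so the error is $\prec z^{43}$.

2. **Interleave.** Send the $a$th train through a wire of $P_{k+1}$ cells with $\alpha_\uparrow=aP_k$ and $\alpha_\downarrow=aP_k+W_k-W_{k+1}$. Take the OR over $a$. The result is a $k$-train, and the added error is $\prec z^{41}$.

3. **Repeat.** For $i=0,\dots,14k-1$, replace the signal $x$ by $x\vee x[4^iz^{53}]$. Each pulse becomes a burst of $M=z^{14}$ pulses. Their nominal delays are $z^{53}$ times the integers with $14k$ base-four digits, each equal to 0 or 1. A burst lasts less than $z^{81}$. Wires of $z^{81}$ cells suffice, so the added error is $\prec z^{41}$.

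4. **Transmit.** Send the signal through a wire of $z^{100}$ cells with $\alpha_\uparrow=\alpha_\downarrow=0$. Each edge acquires an error $\prec z^{50}$. By Lemma 7(b), the average of these errors over the rising edges of a burst is
$$\prec\sqrt{z^{100}/M}=z^{43}.$$
The same holds for the falling edges.

5. **Recombine.** For $i=0,\dots,14k-1$, apply Lemma 8 with $\vartheta=1/2$ to $x$ and $x[-4^iz^{53}]$. Two integers with base-four digits in $\{0,1\}$ differ by $4^i$ exactly when they differ only in digit $i$. Hence exactly those pairs of pulses match, and pulses from different bursts never match. At the end, each burst has become one pulse at the original nominal position. Its offset is the average of the $M$ offsets, up to an error $\prec z^{43}$.

The total error is $\prec z^{43}$, which gives (4). There are at most $2z^{100}$ cells and logic steps in series, so the window loses at most $z^{100+o(1)}$. ∎

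### 5.2 The design

Fix a large $k_0$ and let $\kappa=r+m\le2^{91}$. For $k\ge k_0$, *stage $k$* consists of $\kappa^{k-k_0}$ nodes of scale $k$, numbered from 0. It lies immediately to the right of stage $k+1$. The inputs of node $\nu$ come from nodes $\kappa\nu,\dots,\kappa\nu+\kappa-1$ of stage $k+1$, called its *children*. The single node of stage $k_0$ is the *root*. Its output lies in column 0.

Let $H_k$ be the height of $Cz^8$ lanes at scale $k$, with $C$ a sufficiently large integer. For node $\nu$, place operations 1–3 in the rows $[\kappa\nu H_{k+1},\kappa(\nu+1)H_{k+1})$. Place operation 5 and the output in the rows $[\nu H_k,(\nu+1)H_k)$.

In operation 4, each wire moves one lane per cell towards its destination and then runs straight. The stage has height at most $z^{99+o(1)}$, so the wires are long enough. Adjacent wires remain at least $H_k$ apart.

For $k>k_0$, stage $k$ is at distance at least $2^{100(k-1)}$ from column 0. This proves part 1 of the proposition with $\gamma=0.995$.

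Frozen sites separate the subtrees of distinct children. Given deterministic inputs further upstream, their outputs are therefore independent.

### 5.3 Cancelling the bias

Fix $K>k_0$. Replace the output of each node $v$ of stage $K$ by a single deterministic pulse, with index 0 and offset $\xi_v$. All spins of its lane switch together, and spins outside these lanes are 0. Call these nodes *sources*. A node of stage $k$ should then emit pulses indexed by $0\le n<r^{K-k}$.

The errors in (4) need not be centred, and their means can depend on the node and the pulse. We choose $\xi$ to cancel all of them.

For each node $v$ of a stage $k<K$, define $X_v(n)$ for every outcome as a bounded measurable function of its output. We require it to equal the offset whenever the output near $nP_k$ is a train with offsets at most $z^{47}$. At the sources put $X_v(0)=\xi_v$.

Let $\mathcal A$ be the linear map appearing in (4):
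$$(\mathcal AX)_v(rn+a)=\theta X_{v_a}(n)+\frac{1-\theta}{m}\sum_{w\text{ common child of }v}X_w(n),$$
where $v_a$ is the $a$th special child. Let $F_v$ be $X_v-(\mathcal AX)_v$, with each coordinate truncated to $[-z^{44},z^{44}]$. Define $\hat X$ recursively by
$$\hat X=\xi\ \text{ at the sources},\qquad \hat X=\mathcal A\hat X+F\ \text{ elsewhere}.\tag{5}$$
Each $\hat X_v$ depends only on the noise in the subtree of $v$.

**Means.** Let $\mathcal B$ be the finite-dimensional box of arrays $e=(e_v(n))$ satisfying $|e_v(n)|\le2^{44k}$ at stage $k$, for $k_0\le k<K$. Given $e\in\mathcal B$, define an array $x$ as follows. It is zero at the root and at every common child, and
$$x_{v_a}(n)=\theta^{-1}\big(x_v(rn+a)-e_v(rn+a)\big).$$
Then $x=\mathcal Ax+e$. By induction, at stage $k$,
$$|x_v(n)|\le2^{45k}\sum_{i=k_0}^{k-1}2^{-i}\le z^{45}.$$

Use the values of $x$ at stage $K$ as the source offsets, and set $\Psi(e)=\mathbb EF\in\mathcal B$.

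The map $\Psi$ is continuous. For fixed source offsets, almost surely no adjacent site rings exactly when a source switches. A sufficiently small change of the offsets then leaves all downstream trajectories unchanged, and dominated convergence applies.

By Brouwer's theorem, $\Psi$ has a fixed point. For the corresponding sources, taking expectations in (5) gives $\mathbb E\hat X=x$.

**Fluctuations.** For a real random variable $Y$, let $\|Y\|_*$ be the least $s\ge0$ such that
$$\mathbb Ee^{\lambda(Y-\mathbb EY)}\le e^{\lambda^2s^2/2}\qquad\text{for all }\lambda\in\mathbb R.$$
This is a seminorm, and its square is subadditive over independent summands. Hoeffding's lemma gives $\|Y\|_*\le\|Y\|_\infty$.

Let $s_k$ be the largest seminorm of a coordinate of $\hat X$ at stage $k$. Then $s_K=0$, and independence of the children gives
$$s_k\le(\theta^2+1/m)^{1/2}s_{k+1}+2^{44k}=2^{-44.5}s_{k+1}+2^{44k}.$$
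No independence between $F_v$ and the inputs of $v$ is needed here. Induction yields $s_k\le4z^{44}$. Together with the bound on the means, this shows that
$$|\hat X_v(n)|\le z^{46}\quad\text{w.o.p., uniformly in }K,\ v,\ n.\tag{6}$$

### 5.4 The signal at the root

Put $P=P_{k_0}$ and fix $0\le n_0<r^{K-k_0}$. Define the windows $I_k=n_0P\pm2^{102k}$.

Suppose that on $I_{k+1}$ all outputs of stage $k+1$ are trains with offsets $X=\hat X$ bounded by $(2z)^{46}$. This is true for the sources. By Lemma 9, w.o.p. the outputs of stage $k$ are trains on $I_k$, and the truncation defining $F$ has no effect there. Thus $X=\hat X$ there too, and (6) bounds the offsets by $z^{46}$.

Only polynomially many nodes and pulses, in terms of $z$, are involved at stage $k$. We also require that the whole stage be good on $I_k$. The total failure probability is at most $\sum_{k\ge k_0}C2^{-k}$, uniformly in $K$ and $n_0$. This is below $0.1$ for large $k_0$.

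Outside the failure event, the root has value 1 at $n_0P+t_1$ and value 0 at $n_0P+t_0$, where $t_1=W_{k_0}/2$ and $t_0=P/2$. Let $\phi$ be the recursive majority of the lines of the root's output track. It equals the value of the track whenever that value exists.

It remains to remove the freezing. Run the frozen and the original systems with the same noise and sources. Suppose that, outside the failure event, they disagree at a spin read by $\phi$ at one of these two times.

Trace the disagreement backwards through live sites. By regularity, the path stays in $I_k$ while in stage $k$. The sources agree, so it must reach a frozen site, say in stage $k$. The next $h=h_{\lceil\sqrt k\rceil}$ sites towards the root are live and blank. At least half of them lie consecutively in one stage, either $k$ or $k-1$. This contradicts regularity.

The estimates therefore hold for the original system. Taking $K$ large proves Proposition 5. ∎

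## 6. Proofs of the theorems

**Lemma 10.** Consider a finite-range particle system, a local function $\phi$ and $\delta>0$. Suppose that for each $N$ there is a process $\eta^N$ which, on an initial event of probability tending to one, follows the rates of the system within distance $N$ of the origin. Suppose also that
$$\mathbb E\phi(\eta^N_{nP+t_1})-\mathbb E\phi(\eta^N_{nP+t_0})\ge\delta\qquad(0\le n<N).$$
Then every weak limit point $\mu$ of $N^{-1}\sum_{n<N}\operatorname{Law}(\eta^N_{nP})$ lies on a periodic orbit.

*Proof.* For local $f$ and fixed $t$, finite speed of propagation [2] gives
$$\mathbb Ef(\eta^N_{s+t})-\mathbb E(S(t)f)(\eta^N_s)\longrightarrow0,$$
uniformly in $s\ge0$. The function $S(t)f$ is continuous. Taking $t=P$ and telescoping shows that $\mu S(P)=\mu$. Taking $t=t_1$ and $t=t_0$ shows that $\mu S(t_1)\phi-\mu S(t_0)\phi\ge\delta$. ∎

### Proof of Theorem 2

Let all labels be correct, and reset each spin to a fair coin at rate $\varepsilon$. Conditions (E1)–(E3) hold. With the design from Proposition 5, the flip rates are
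$$0\to1:\ \lambda_1f+\varepsilon/2,\qquad\qquad 1\to0:\ \lambda_0(1-f)+\varepsilon/2.$$
These rates are positive and attractive. Apply Lemma 10. ∎

### Proof of Theorem 1

We store the design in low-temperature Ising planes. Let $\pi^\pm$ be the pure phases of the planar Ising model at inverse temperature $\beta$. Let $\pi_L^+$ be the Gibbs measure in a centred $L\times L$ box with plus boundary conditions. We use the following facts for large $\beta$.

- We have $\pi^+(\sigma_0=-1)\to0$ as $\beta\to\infty$, and $\pi^+_L(\sigma_0)-\pi^+(\sigma_0)\le Ce^{-L/C}$. These are standard low-temperature estimates [15].
- For $L=2^n-1$ and every $\delta>0$, the heat-bath dynamics for $\pi_L^+$ has mixing time $T_{\rm mix}\le\exp(C_{\beta,\delta}L^\delta)$. This is due to Martinelli and Toninelli [16].

Fix a surjection from some $\{-1,1\}^B$ onto the set of labels, and choose one codeword for each label. A site $(x,y)\in\mathbb Z^2\times\mathbb Z^2$ carries a spin $\eta$ and a word $\tau\in\{-1,1\}^B$. It has two rate-one clocks.

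At the first clock, $\eta$ is updated as in Section 2 within the plane $\mathbb Z^2\times\{y\}$, using the label encoded by $\tau$.

At the second clock, the $B$ coordinates of $\tau$ undergo independent Ising heat-bath updates within the plane $\{x\}\times\mathbb Z^2$. At the same time, with probability $\varepsilon/2$, the spin $\eta$ is reset to a fair coin.

This system is translation invariant and has finite range. The second clock gives every single-site transition a positive rate.

Given a design, run each Ising coordinate in $\{x\}\times\mathbb Z^2$ in the stationary pure phase specified by the codeword for $x$. Use the product of these phases, which the simultaneous updates preserve. The plane $y=0$ then follows the model of Section 2, and (E1) holds.

A wrong word in a unit time interval is either present initially or produced at a ring. Its probability is at most $2B\pi^+(\sigma_0=-1)$. Thus (E2) holds for large $\beta$.

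For (E3), restart the Ising plane from its constant codeword at a time $s$ before each of the intervals, using the same clocks and update variables. The restarted error processes on the different intervals are independent.

By monotonicity and comparison with a box, at any time at least $s$ after the restart, a coordinate at the origin differs from its stationary version with probability at most
$$Ce^{-s/T_{\rm mix}}+Ce^{-L/C}.$$
Take $L$ of order $(\log s)^2$ and $\delta=1/4$. This bound decays faster than every power of $s$. A discrepancy lasts until the next ring at its site, so controlling a whole interval costs only a factor $C(1+s)$. This proves (E3).

Proposition 5 now supplies a design and sources for the plane $y=0$. Lemma 10 gives a periodic orbit on $\mathbb Z^4$. For $d>4$, take independent copies on parallel sublattices. ∎

### Proof of Theorem 3

We replicate the design of Theorem 2 so that copies of its root have positive density. The layout is the H-tree familiar from circuit design.

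Let $T$ be a rooted tree whose leaves all have the same depth. Write $i(v)$ for the height of a vertex above the leaves. Form a network with vertices
$$(v,y),\qquad v\in T,\quad |y|\le C(1+i(v))^\gamma.$$
Give $(v,y)$ the rule of the site $(-i(v),y)$, reading from the vertices over the parent of $v$. Missing vertices are read as 0, which affects no rule by part 1 of Proposition 5.

Drive the vertices over the root of $T$ by the corresponding column of an independent copy of the process in Proposition 5, with $L$ larger than the height of $T$. The spins over every leaf then have the same law as those of column 0.

We embed such networks in $\mathbb Z^2$. For a large constant $A_0$, put
$$w_n=\lceil A_02^{\gamma n}\rceil,\qquad b_0=w_1,\qquad a_n=b_{n-1}+2w_{n+1}+1,\qquad b_n=a_n+b_{n-1}.$$
Let $T_0$ be a point. Construct $T_n$ by joining the origin horizontally to the two points $(\pm a_n,0)$, and joining these vertically to four copies of $T_{n-1}$ rooted at $(\pm a_n,\pm a_n)$. These six segments, and the enclosing square $[-b_n,b_n]^2$, have *generation* $n$.

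Since $\gamma<1$, both $b_n$ and the height of $T_n$ are $O(A_02^n)$. For large $A_0$, every vertex over a generation-$n$ segment therefore satisfies $|y|\le w_n$.

Place $(v,y)$ at $v+(y,y)$. Network edges then have length at most two in the sup norm. The map is injective over each segment, and the image of a generation-$n$ segment stays in its own square.

By the choice of $a_n$, this image avoids all squares of generation $n-2$. Squares of the same generation are disjoint. Each lattice site is thus covered by at most two generations, and receives at most twelve vertices. The $4^n$ leaves have density bounded below in $[-b_n,b_n]^2$.

Give each lattice site twelve slots. A slot holds a spin and unchanging data: a label, relative addresses of its parents, and its row number if it lies over a leaf. Updating each spin according to these data defines one translation-invariant, finite-range system with a finite alphabet.

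Let $\tilde\phi$ evaluate $\phi$ at the leaf located at the origin, and be zero if there is no such leaf. This is a local function. Translate the driven network for $T_n$ by a uniform vector in $[-b_n,b_n]^2$, and fill unused slots with blanks. For $n$ large in terms of $N$, Lemma 10 applies to $\tilde\phi$, because the leaves have positive density. The spatial averaging makes the limit $\mu$, and hence its whole orbit, translation invariant.

For $d>2$, take independent copies on parallel planes. ∎

### Proof of Corollary 4

Some local function has a nonconstant $P$-periodic expectation along the orbit. Choose $\omega>0$ in $(2\pi/P)\mathbb Z$ at which this expectation has a nonzero Fourier coefficient.

Let $\tau$ be uniform on $\mathbb R/P\mathbb Z$, and start the process from $\mu S(\tau)$. The pair $(\tau+t,\eta_t)$ is stationary. The function defined by
$$g(\eta_0)=\mathbb E[e^{i\omega\tau}\mid\eta_0]$$
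is not almost surely zero. The Markov property and stationarity give
$$\mathbb E[g(\eta_0)\mid\eta_t]=\mathbb E[e^{i\omega\tau}\mid\eta_t]=e^{-i\omega t}g(\eta_t).$$
This conditional expectation has the same $L^2$ norm as $g(\eta_0)$, so it equals $g(\eta_0)$. In particular, the event $\{g\ne0\}$ is invariant. Condition on it and take $\Theta=\arg g$. ∎

## References

1. G. Giacomin, C. Poquet, A. Shapira, *Small noise and long time phase diffusion in stochastic limit cycle oscillators*, arXiv:1512.04436.
2. T. M. Liggett, *Interacting Particle Systems*, Springer, 1985.
3. T. S. Mountford, *A coupling of infinite particle systems*, J. Math. Kyoto Univ. 35 (1995).
4. A. F. Ramírez, S. R. S. Varadhan, *Relative entropy and mixing properties of interacting particle systems*, J. Math. Kyoto Univ. 36 (1996).
5. B. Jahnel, J. Köppl, *On the long-time behaviour of reversible interacting particle systems in one and two dimensions*, Probab. Math. Phys. 6 (2025), 479–503.
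6. G. Grinstein, D. Mukamel, R. Seidin, C. H. Bennett, *Temporally periodic phases and kinetic roughening*, Phys. Rev. Lett. 70 (1993).
7. C. Maes, S. Shlosman, *Rotating states in driven clock- and XY-models*, J. Stat. Phys. 144 (2011).
8. B. Jahnel, C. Külske, *A class of nonergodic interacting particle systems with unique invariant measure*, Ann. Appl. Probab. 24 (2014).
9. B. Jahnel, J. Köppl, *Time-periodic behaviour in one- and two-dimensional interacting particle systems*, arXiv:2402.12300.
10. J. von Neumann, *Probabilistic logics and the synthesis of reliable organisms from unreliable components*, in Automata Studies, Princeton, 1956.
11. B. S. Cirel'son, *Reliable storage of information in a system of unreliable components with local interactions*, Lecture Notes in Math. 653, Springer, 1978.
12. P. Gács, *Reliable cellular automata with self-organization*, J. Stat. Phys. 103 (2001).
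13. T. K. Srikanth, S. Toueg, *Optimal clock synchronization*, J. ACM 34 (1987).
14. P. Gács, J. Reif, *A simple three-dimensional real-time reliable cellular array*, J. Comput. System Sci. 36 (1988).
15. S. Friedli, Y. Velenik, *Statistical Mechanics of Lattice Systems*, Cambridge University Press, 2017.
16. F. Martinelli, F. L. Toninelli, *On the mixing time of the 2D stochastic Ising model with "plus" boundary conditions at low temperature*, Comm. Math. Phys. 296 (2010), arXiv:0905.3040.
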